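\documentclass[10pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Jac}{Jac}

\title{Galois sections of once-punctured elliptic curves}
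\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve $y^2=x(x^2+ax+b)$ over $\Q$ with $b<0$, for instance any elliptic curve whose $2$-torsion is rational. We prove that every locally geometric section of the \'etale homotopy exact sequence of $E\setminus\{O\}$ is cuspidal or comes from a rational point. Together with the $p$-adic section conjecture, whose proof was announced recently, this gives Grothendieck's section conjecture for these curves, with no hypothesis on the rank or on the Tate--Shafarevich group. The result is a special case of a theorem on curves carrying a function with three even fibres.
\end{abstract}

\maketitle

\section{Introduction}\label{s:introduction}

A hyperbolic curve $U$ over a number field $K$ gives rise to an exact sequence of \'etale fundamental groups
\begin{equation}\label{eq:homotopy}
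1\to \Delta_U\to \Pi_U\to G_K\to 1 .
\end{equation}
We call a section of~\eqref{eq:homotopy} \textit{geometric} if it comes from a $K$-rational point of $U$, or if its image lies in a decomposition group of a $K$-rational cusp. Grothendieck's section conjecture asserts that all sections are geometric; the point or cusp is then known to be unique (see \cite{stix-book}). A section is called \textit{Selmer} if it becomes geometric over every nonarchimedean completion of $K$. The $p$-adic section conjecture, proved in the recent preprint~\cite{openai}, implies that all sections are Selmer. What remains is to recover a rational point from the local ones.

By a theorem of Stoll \cite[\S8]{stoll} this can be done when the Jacobian of the completion of $U$ has a nonzero quotient of rank zero with finite Tate--Shafarevich group. Steklov \cite{steklov-fermat} and Zhou \cite{zhou} have reduced the Fermat curves over $\Q$ to this situation. For other affine curves the results of Stix \cite{stix-birational}, Betts--Kumpitsch--L\"udtke \cite{bkl} and Steklov \cite{steklov} need an additional hypothesis on the section, such as integrality of almost all of its local points. In particular, as far as we know, the conjecture is open for every once-punctured elliptic curve of positive rank. We prove the following.

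\begin{theorem}\label{thm:elliptic}
Let $E$ be the elliptic curve $y^2=x(x^2+ax+b)$, where $a,b\in\Q$ and $b<0$. Then every Selmer section of $E\setminus\{O\}$ over $\Q$ is geometric.
\end{theorem}

Every elliptic curve over $\Q$ with rational $2$-torsion has such an equation, as one sees by moving the middle root to $0$. Thus the theorem applies to all congruent number curves and to all quadratic twists of Legendre curves. On $E\setminus\{O\}$ the function $x(x^2+ax+b)$ is a square, so Theorem~\ref{thm:elliptic} is contained in our main result.

\begin{theorem}\label{thm:main}
Let $U$ be a hyperbolic curve over $\Q$ and let $a,b\in \Q$ with $b<0$. Suppose that $U$ has a nonconstant regular function $x$ such that all zeros of $x(x^2+ax+b)$ on $U$ have even order. Then every Selmer section of $U$ is geometric.
\end{theorem}

\begin{corollary}\label{cor:main}
The section conjecture holds for the curves of Theorem~\ref{thm:main}. In particular, it holds for the once-punctured elliptic curves of Theorem~\ref{thm:elliptic} and for every affine curve $y^2=x(x^2+ax+b)f(x)$ over $\Q$ with $b<0$ and squarefree right-hand side.
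\end{corollary}

The preprint~\cite{openai} is needed only to pass from Theorem~\ref{thm:main} to Corollary~\ref{cor:main}.

Let us describe the argument and the contents of the paper. By a theorem of Porowski \cite{porowski-families}, it suffices to show that sufficiently many local points of the section lie in a fixed finite subscheme; this is explained in Section~\ref{s:selmer}. In Section~\ref{s:gl2} we consider a family of abelian varieties of $\GL_2$-type over a \emph{proper} curve over a totally real field. A section defines a finitely ramified compatible system, and modularity attaches an abelian variety to it, as in \cite{helm-voloch} and \cite{pvz}. There is no evident reason for this abelian variety to be a member of the family. We show that it is one as soon as the system is supercuspidal at a single place, and hence that the local point at this place is algebraic. In Section~\ref{s:hypergeometric} we obtain such families from hypergeometric curves with finite local monodromy. (Hypergeometric families were combined with modularity in \cite{darmon} and \cite{alpoge}.)

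One algebraic local point does not determine the section. We therefore apply the construction infinitely many times and read off Kummer classes of the section. For an elliptic curve the way to do this depends on the real component singled out by the section. The unbounded component leads to three real cusps, where we vary the family (Section~\ref{s:real}). The bounded component leads to two complex conjugate cusps. There we keep one family and pull it back along infinitely many functions, defined on a dihedral tower of coverings with totally real fibres (Section~\ref{s:conjugate}). The two cases are put together in Section~\ref{s:main}.

We do not settle the conjecture for all once-punctured elliptic curves over $\Q$. The hypothesis on $E$ is what makes the auxiliary fields totally real, and we do not know how to remove it.

\section{Selmer sections}\label{s:selmer}

Let $U$ be a hyperbolic curve over a number field $K\subset\Qbar$, with smooth completion $X$. Let $\widetilde U\to U$ be a universal pro-\'etale covering, $\widetilde X$ the normalization of $X$ in $\widetilde U$, and $\cO\supset\Qbar$ the ring of regular functions on $\widetilde U$. If all zeros of a nonzero function $f\in\cO$ have order divisible by $n$, then $f$ has an $n$-th root in $\cO$.

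Fix a section $s$ of~\eqref{eq:homotopy}. Through $s$ the group $G_K$ acts on $\cO$, extending its action on $\Qbar$. The \textit{field of definition} of $f\in\cO$ is the number field fixed by the stabilizer of $f$. A \textit{neighbourhood} of $s$ is a finite \'etale covering of $U$ given by an open subgroup of $\Pi_U$ containing $s(G_K)$. A function fixed by $G_L$ is a regular function on a neighbourhood of $s|_{G_L}$. The neighbourhoods whose completions have genus at least two are cofinal.

The section $s$ is geometric if and only if it fixes a point of $\widetilde X(\Qbar)$. It is Selmer if and only if, for each finite place $v$ and each $K$-embedding $\Qbar\to\overline{K}_v$, there is a point $\tilde x_v\in\widetilde X(\overline K_v)$ fixed by the decomposition group $G_v$. We then have
\begin{equation}\label{eq:evaluation}
(\sigma f)(\tilde x_v)=\sigma\bigl(f(\tilde x_v)\bigr)\quad\text{in }\mathbb P^1(\overline K_v),\qquad\text{for all }\sigma\in G_v,\ f\in\cO .
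\end{equation}
The image $x_v\in X(K_v)$ of $\tilde x_v$ is the \textit{local point} of $s$ at $v$. It is unique, because distinct $K_v$-points of a proper curve of genus at least two have nonconjugate sections. Selmer sections and their local points are compatible with extending $K$, with passing to a neighbourhood, and with nonconstant morphisms of hyperbolic curves.

\begin{remark}\label{rem:local}
By \cite[Thm.~1.1]{openai}, every section of a proper curve of genus at least two over a finite extension of $\Q_p$ comes from a unique rational point. Applied to the completions of the neighbourhoods of $s$, this gives a compatible system of $K_v$-points, that is, a point $\tilde x_v$. Hence every section is Selmer, and Theorem~\ref{thm:main} implies Corollary~\ref{cor:main}. We will also use the real analogue: every section of a proper hyperbolic curve over $\R$ comes from a real point \cite[Cor.~3.13]{mochizuki}.
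\end{remark}

A set of finite places of a number field has \textit{strongly positive density} if its preimage in every finite extension has positive upper density. We need the following result.

\begin{theorem}[{\cite[Thm.~1.5]{porowski-families}}]\label{thm:porowski}
Let $Y$ be a proper hyperbolic curve with stable reduction over a number field. If the local points of two Selmer sections of $Y$ have the same reductions on a set of strongly positive density, then the sections are conjugate.
\end{theorem}

For sets of density one, the next criterion follows from \cite[Thm.~8.2]{stoll}, or from the finite covering property \cite[Thm.~1.2]{porowski-conjugate}.

\begin{proposition}\label{prop:finite}
Let $s$ be a Selmer section of $U$, let $L/K$ be a finite extension and let $Z\subset X_L$ be a finite subscheme. If $x_w\in Z(L_w)$ for all places $w$ of $L$ in a set of strongly positive density, then $s$ is geometric.
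\end{proposition}

\begin{proof}
Let $Y$ be the completion of a neighbourhood of $s$, of genus at least two, and let $y_v$ be the local points on $Y$. Enlarge $L$ so that $L/K$ is Galois, $Y_L$ has stable reduction, and all points of $Y$ above $Z$ are $L$-rational.

If a finite union of sets has strongly positive density then so does one of them, since otherwise they all acquire density zero in a common extension. So there is a point $y\in Y(L)$ with $y_w=y$ on a set of strongly positive density. By Theorem~\ref{thm:porowski} the section of $Y_L$ induced by $s$ comes from $y$. Hence $y_w=y$ for every $w$. As $y_w$ is defined over the completion of $K$ below $w$, all decomposition groups in $\Gal(L/K)$ fix $y$, and $y\in Y(K)$.

These rational points are compatible as $Y$ varies, because the local points are. They define a point of $\widetilde X(\Qbar)$ fixed by $s$.
\end{proof}

\begin{corollary}\label{cor:pushforward}
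Let $s$ be a Selmer section, $L/K$ a finite extension, $V$ a neighbourhood of $s|_{G_L}$ and $V\to V'$ a nonconstant $L$-morphism to a hyperbolic curve. If the induced section of $V'$ is geometric, then so is $s$.
\end{corollary}

\begin{proof}
The local points on the completion of $V$ lie in a single fibre, so Proposition~\ref{prop:finite} applies.
\end{proof}

Let $\ell$ be a prime and $f\in\cO^\times$ a unit fixed by $G_L$. The action of $G_L$ on a compatible system of $\ell$-power roots of $f$ defines a cocycle $G_L\to\Z_\ell(1)$, whose class is the \textit{$\ell$-adic Kummer class} of $f$. By~\eqref{eq:evaluation}, its restriction to $G_w$ is the Kummer class of $f(\tilde x_w)\in L_w^\times$ whenever this value is neither $0$ nor $\infty$. The torsion subgroup of $H^1(G_L,\Z_\ell(1))$ is $\mu_{\ell^\infty}(L)$, and the class of a constant is torsion only if the constant is a root of unity.

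\begin{lemma}\label{lem:kummer}
Let $\kappa\colon G_L\to\Z_\ell(1)$ be a continuous cocycle, let $\chi$ be the $\ell$-adic cyclotomic character of $G_L$, and let $G_\infty$ be its kernel.
\begin{enumerate}
\item The class of $\kappa$ is torsion if and only if $\kappa(G_\infty)=0$.
\item If it is not torsion, there is $\sigma\in G_L$ such that $\kappa(\sigma)=0$ and $\chi(\sigma)\ne1$.
\item Let $\kappa'$ be a second continuous cocycle. Suppose that $\kappa'(\sigma)=\kappa(\sigma)$ whenever $\kappa(\sigma)\in(\chi(\sigma)-1)\Z_\ell(1)$. Then the class of $\kappa-\kappa'$ is torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the inflation-restriction sequence, since $H^1(G_L/G_\infty,\Z_\ell(1))$ is finite.

For (2), write $\kappa(G_\infty)=\ell^n\Z_\ell(1)$ and choose $\sigma_0$ such that $\chi(\sigma_0)\equiv 1 \pmod \ell$ has infinite order. Then $\kappa(\sigma_0^{\ell^n})\in\ell^n\Z_\ell(1)$, and we obtain $\sigma$ by multiplying $\sigma_0^{\ell^n}$ by an element of $G_\infty$.

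In (3), if $\kappa(G_\infty)=0$ then the hypothesis applies to every element of $G_\infty$. Otherwise take $\sigma$ as in (2). For $\eta\in G_\infty$ with $\kappa(\eta)\in(\chi(\sigma)-1)\Z_\ell(1)$, the hypothesis applies to $\sigma$ and to $\eta\sigma$, and gives $\kappa'(\eta)=\kappa(\eta)$. These $\eta$ form an open subgroup of $G_\infty$. In both cases $\kappa-\kappa'$ vanishes on $G_\infty$, and we conclude by (1).
\end{proof}

\begin{lemma}\label{lem:sign}
Let $c\in G_K$ be a complex conjugation and $u\in\cO^\times$. If $u\cdot c(u)$ is a root of unity, then $u\cdot c(u)=1$.
\end{lemma}

\begin{proof}
Let $u'$ be a square root of $u$. Then $u'\cdot c(u')$ is a root of unity fixed by $c$, so it equals $\pm1$. Its square is $u\cdot c(u)$.
\end{proof}

\section{Families of $\GL_2$-type}\label{s:gl2}

For an abelian variety $B$ in characteristic zero, $T(B)$ denotes the full Tate module. We say that $B$ is of \textit{$\GL_2(M)$-type} if a number field $M$ of degree $\dim B$ acts on it, up to isogeny, over the base field. For each finite place $\lambda$ of $M$ we then have a two-dimensional Galois representation $V_\lambda(B)$ over $M_\lambda$.

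We begin with local statements. Let $k$ be a finite extension of $\Q_p$ whose residue field has $q$ elements.

\begin{definition}
An abelian variety $B$ of $\GL_2(M)$-type over $k$ is \textit{supercuspidal} if $V_\lambda(B)$ is absolutely irreducible for some $\lambda\nmid p$.
\end{definition}

\begin{lemma}\label{lem:criterion}
Let $\lambda\nmid p$ and let $\ell$ be a prime not dividing $p(q-1)$. Suppose that the ratio of the eigenvalues of some element of the inertia group on $V_\lambda(B)$ is a root of unity of order divisible by $\ell$. Then $B$ is supercuspidal.
\end{lemma}

\begin{proof}
Otherwise the semisimplification is a sum of two characters of $G_k$. By local class field theory their quotient, restricted to inertia, factors through $\cO_k^\times$. The finite quotients of this group have order prime to $\ell$.
\end{proof}

Tate modules do not determine an abelian variety over $k$ up to isogeny. The failure comes from the endomorphisms of the special fibre, as does the centralizer of Frobenius in \cite{lv} and \cite{betts-stix}. In the supercuspidal case it disappears; compare the description in \cite{volkov} of the Tate modules of elliptic curves over $\Q_p$.

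\begin{lemma}\label{lem:rigidity}
Let $A$ and $B$ be of $\GL_2(M)$-type over $k$, with $B$ supercuspidal.
\begin{enumerate}
\item The representation $V_\lambda(B)$ is absolutely irreducible for every $\lambda\nmid p$.
\item If $V_\lambda(A)\cong V_\lambda(B)$ for all $\lambda$, then there is an $M$-linear isogeny $\varphi\colon A\to B$, and $\Hom_{G_k}(V_\lambda(A),V_\lambda(B))=M_\lambda\varphi$ for all $\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_0\nmid p$ be such that $V_{\lambda_0}(B)$ is absolutely irreducible. The monodromy operator on it is zero, because its kernel is a nonzero subrepresentation. The character group of the toric part of the semistable reduction of $B$, tensored with $\Q$, is an $M$-vector space whose dimension is the rank of this operator. So $B$ has potentially good reduction, and in the situation of (2) so does $A$.

Choose a finite Galois extension $k'/k$, with group $\Gamma$, over which both have good reduction. The group $\Gamma$ acts semilinearly on the special fibres $\bar A$ and $\bar B$. Put
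\[
H=\bigl(\Hom_M(\bar A,\bar B)\otimes\Q\bigr)^\Gamma .
\]
By Tate's theorem over finite fields \cite{waterhouse-milne} we have $H\otimes_MM_\lambda=\Hom_{G_k}(V_\lambda(A),V_\lambda(B))$ for $\lambda\nmid p$. Taking $\lambda=\lambda_0$ shows that $\dim_MH=1$. The case $A=B$ proves (1), since the representations in question are semisimple.

At $p$, the same theorem identifies $H\otimes\Q_p$ with the space of $M$-linear $\Gamma$-invariant elements of $\Hom(\bar A[p^\infty],\bar B[p^\infty])\otimes\Q$. By \cite{tate}, a homomorphism of $p$-adic Tate modules over $k'$ comes from a homomorphism of $p$-divisible groups over $\cO_{k'}$. Reduction of such homomorphisms is injective, so for $\lambda\mid p$ we obtain an injection
\[
\Hom_{G_k}(V_\lambda(A),V_\lambda(B))\hookrightarrow H\otimes_MM_\lambda .
\]
Its source is nonzero by assumption and its target has dimension one, so it is bijective. Thus, for nonzero $h\in H$, the map induced on $p$-divisible groups by a suitable integer multiple of $h$ lifts to $\cO_{k'}$. By the Serre--Tate theorem \cite{katz} and Grothendieck's existence theorem, this multiple lifts to a homomorphism $\varphi\colon A_{k'}\to B_{k'}$. It is $\Gamma$-invariant, hence defined over $k$. It spans each $\Hom_{G_k}(V_\lambda(A),V_\lambda(B))$, and these spaces contain isomorphisms, so $\varphi$ is an isogeny.
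\end{proof}

For the rest of this section, $F$ is a totally real number field, $Y$ is a proper hyperbolic curve over $F$, and $\cB\to Y$ is an abelian scheme of $\GL_2(M)$-type with infinite geometric monodromy. Let $s$ be a Selmer section of $Y$ with local points $y_w$. We assume that:
\begin{quote}
The fibre $\cB_{y_v}$ is supercuspidal for some finite place $v$.
\end{quote}
Fix an embedding $\Qbar\to\overline F_v$. Taking $\tilde y_v$ as a base point, $s$ gives an action of $G_F$ on $T(\cB_{y_v})$ which extends the action of $G_v$. We denote this module by $T(s)$ and its $\lambda$-adic components by $V_\lambda(s)$. For every finite place $w$ the restriction of $T(s)$ to $G_w$ is isomorphic to $T(\cB_{y_w})$.

The next proposition is a standard consequence of potential modularity; compare \cite{snowden}.

\begin{proposition}\label{prop:modularity}
There is an abelian variety $A$ of $\GL_2(M)$-type over $F$ such that $V_\lambda(A)\cong V_\lambda(s)$ for all $\lambda$.
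\end{proposition}

\begin{proof}
Since $Y$ is proper, $\cB_{y_w}$ has good reduction for all $w$ outside a finite set. At a real place, $s$ comes from a real point $y$. Complex conjugation acts $M$-linearly on $H_1(\cB_y(\C),\Q)$, and its two eigenspaces have dimension one over $M$. Thus $V_\lambda(s)$ is totally odd. It also follows that the Lie algebra of $\cB_y$ is free of rank one over $M\otimes\R$. The characteristic polynomial of an element of $M$ on the Lie algebra is constant on $Y$. So for $w$ and $\lambda$ of the same residue characteristic, $V_\lambda(\cB_{y_w})$ has the two distinct Hodge--Tate weights of an elliptic curve at every embedding.

Consequently the semisimplifications of the $V_\lambda(s)$ form a regular, totally odd, weakly compatible system, polarized by its determinant. It is irreducible by Lemma~\ref{lem:rigidity}(1). By \cite[Thm.~5.4.1]{blggt}, every such system becomes automorphic over a finite totally real Galois extension $F'/F$.

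Let $F_1\subset F'$ be the decomposition field of a place above $v$, and let $v_1$ be the induced place, so that $(F_1)_{v_1}=F_v$. Fix $\lambda$ prime to $v$. As $F'/F_1$ is solvable, solvable descent shows that $V_\lambda(s)|_{G_{F_1}}$ is attached to a Hilbert cusp form of parallel weight two. By local-global compatibility this form is supercuspidal at $v_1$ (see \cite[\S\S2.1--2.2]{blggt} for both facts). The Jacquet--Langlands correspondence therefore transfers it to a Shimura curve, and by \cite{carayol} our representation occurs in the Tate module of an abelian variety over $F_1$. By restriction of scalars, $V_\lambda(s)$ occurs, after extension of coefficients, in the Tate module of a simple abelian variety $A_0$ over $F$.

Let $D_0=\End_F(A_0)\otimes\Q$ have centre $M_0$ and dimension $n^2$ over $M_0$. By Faltings's theorem \cite{faltings}, the Tate module of $A_0$ with algebraically closed coefficients is a sum of irreducible representations indexed by the embeddings of $M_0$. They are pairwise nonisomorphic, have the same dimension, and occur with multiplicity $n$. This dimension is two, so $\dim A_0=n[M_0:\Q]$. At a real place, the invariants of complex conjugation in $H_1(A_0(\C),\Q)$ form a $D_0$-vector space of dimension $\dim A_0$ over $\Q$. Hence $n=1$, and $A_0$ is of $\GL_2(M_0)$-type.

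The Frobenius traces of $A_0$ generate $M_0$, so comparison with $V_\lambda(s)$ embeds $M_0$ in $M$. The representations attached to $A=A_0\otimes_{M_0}M$ are absolutely irreducible and have the same Frobenius traces as those attached to $s$. They are therefore isomorphic to them.
\end{proof}

\begin{theorem}\label{thm:descent}
There are an abelian variety $A$ over $F$ and an isomorphism $\varphi\colon A_{F_v}\to\cB_{y_v}$ such that the induced map $T(A)\to T(s)$ is $G_F$-equivariant. The point $y_v$ is algebraic over $F$. If $\cB_{y_v}$ has complex multiplication over $\overline F_v$, then $s$ is geometric.
\end{theorem}

\begin{proof}
Take $A$ from Proposition~\ref{prop:modularity} and an isogeny $\varphi$ from Lemma~\ref{lem:rigidity}. By that lemma, a $G_F$-isomorphism $V_\lambda(A)\to V_\lambda(s)$ is a scalar multiple of $\varphi$. So $\varphi$ is $G_F$-equivariant on every $V_\lambda(A)$. Its kernel is then defined over $F$, and dividing $A$ by it proves the first assertion.

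Fix a polarization of $\cB$. The resulting map from $Y$ to the moduli space of polarized abelian varieties is nonconstant, so it has finite fibres. It sends $y_v$ to an algebraic point, which proves the second assertion.

Suppose now that $A$ has complex multiplication by an order in a product $\Phi$ of CM fields. Let $L$ be a finite Galois extension of $\Q$ which contains $F$, splits $\Phi$, and over which all endomorphisms of $A$ are defined. Consider a place $w$ of $L$ of degree one, above a sufficiently large prime $p$, and put $B=\cB_{y_w}$. Over $\cO_{L_w}$ the $p$-divisible group of $A$ is a product of groups of height one. So $A_{L_w}$ is the canonical lift of an ordinary abelian variety. Since $T(B)\cong T(A)$ as $G_w$-modules, the same is true of $B$.

All homomorphisms between the special fibres of canonical lifts can be lifted. By Tate's theorem, for each prime there is thus an isogeny $A_{L_w}\to B$ of degree prime to it. Hence $I=\Hom(A_{L_w},B)$ is locally free of rank one over $\End(A_L)$, and $B\cong I\otimes_{\End(A_L)}A_{L_w}$. By the Jordan--Zassenhaus theorem there are finitely many such modules $I$. An abelian variety has finitely many polarizations of a given degree up to automorphism \cite{narasimhan-nori}. So the points $y_w$ lie in a finite subscheme of $Y_L$ independent of $w$. These places have density one, and Proposition~\ref{prop:finite} shows that $s$ is geometric.
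\end{proof}

\section{Hypergeometric families}\label{s:hypergeometric}

Write $P=\mathbb P^1\setminus\{0,1,\infty\}$, with coordinate $z$, and let $\langle\,\cdot\,\rangle$ denote the fractional part.

\begin{definition}
Let $m\ge3$ and $a_0,a_1,a_2$ be positive integers with $\gcd(m,a_0,a_1,a_2)=1$, and put $a_3=-a_0-a_1-a_2$. We call $(m;a_0,a_1,a_2)$ a \textit{balanced datum} if no $a_i$ and no sum $a_i+a_j$ with $i\ne j$ is divisible by $m$, and
\[
\sum_{i=0}^3\Bigl\langle\frac{ka_i}{m}\Bigr\rangle=2\qquad\text{for all } k\in(\Z/m\Z)^\times .
\]
\end{definition}

\begin{remark}\label{rem:data}
We will use two examples.
\begin{enumerate}
\item The datum $(2N;N,2,N+2)$ is balanced for every odd $N\ge3$. Indeed, for $\beta=k/N$ the sum is $\frac12+\langle\beta\rangle+\langle\beta+\frac12\rangle+\langle-2\beta\rangle=2$. This identity is familiar from the study of Fermat surfaces \cite{aoki-shioda}.
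\item The datum $(24;17,11,1)$ is balanced. For $k=1,11$ the residues of the $ka_i$ are $1,11,17,19$, and for $k=5,7$ they are $5,7,13,23$. Both lists have sum $48$, and the condition is preserved by $k\mapsto -k$. This datum belongs to the arithmetic triangle group of signature $(2,4,6)$.
\end{enumerate}
\end{remark}

Fix a balanced datum, and put $\zeta=\zeta_m$ and $M^+=\Q(\zeta+\zeta^{-1})$. The smooth projective models of the curves
\begin{equation}\label{eq:curve}
y^m=t^{a_0}(t-1)^{a_1}(t-z)^{a_2}
\end{equation}
form a family over $P_{\Z[1/m]}$ with an action of $\mu_m$. Let $\cJ\to P_\Q$ be the part of the Jacobian on which $\mu_m$ acts by faithful characters, with the induced polarization. Over $\Q(\zeta)$ it is of $\GL_2(\Q(\zeta))$-type, and we write $W_\lambda=V_\lambda(\cJ)$.

We recall the classical description of a complex eigenspace $W$ of $\mu_m$ in the homology of $\cJ$ (see \cite{deligne-mostow}). It is an irreducible local system of rank two. Since the datum is balanced, its Hodge numbers are $(1,1)$, and it carries an invariant hermitian form of signature $(1,1)$. For a suitable primitive $m$-th root of unity $\zeta'$, the local monodromy at $z=i$, where $i=0,1$, has eigenvalues $1$ and $\zeta'^{\,a_i+a_2}$. At infinity its eigenvalues are roots of unity with ratio $\zeta'^{\,a_2+a_3}$. So all three local monodromies have distinct eigenvalues and finite order. We denote the first two orders by $n_0$ and $n_1$.

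The identity component of the algebraic monodromy group is semisimple \cite[\S4.2]{deligne}. It acts nontrivially on $W$, because a finite irreducible group cannot preserve an indefinite form. Hence $W$ remains irreducible on every finite covering. In particular, the moduli map of the polarized family $\cJ$ is nonconstant. We let $d$ be an upper bound for the cardinalities of its geometric fibres; it depends only on the datum.

\begin{theorem}\label{thm:algebraic}
Let $F\supset M^+$ be a totally real number field, $U$ a hyperbolic curve over $F$, and $s$ a Selmer section of $U$. Let $z$ be a nonconstant regular function on $U$ such that the zeros of $z$ and of $z-1$ have orders divisible by $n_0$ and by $n_1$, respectively. Then $z^*\cJ$ extends to $U$, and $s$ defines representations $W_\lambda(s)$ of $G_{F(\zeta)}$.

Let $v\mid p$ be a place of $F$ with residue field of order $q$, and let $\ell\nmid p(q-1)$ be a prime. Suppose that for some $\lambda\nmid p$ the inertia group of $F_v(\zeta)$ contains an element whose eigenvalues on $W_\lambda(s)$ have a ratio of finite order divisible by $\ell$. Then $\alpha=z(x_v)$ is algebraic over $F$, and the following hold.
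\begin{enumerate}
\item If $\alpha\in\{0,1,\infty\}$, or if $\cJ_\alpha$ has complex multiplication, then $s$ is geometric.
\item If $\alpha\notin\{0,1,\infty\}$, then $[F(\alpha):F]\le d$. Moreover, for every $\lambda$ the representations $W_\lambda(s)$ and $V_\lambda(\cJ_\alpha)$ are isomorphic on an open subgroup of $G_F$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a neighbourhood of $s$ whose completion $Y$ has genus at least two, and whose geometric fundamental group acts trivially on the $3$-torsion of $z^*\cJ$ and on the determinants of all eigenspaces $W$. This is possible because the determinants have finite order. The local monodromies at the cusps have finite order and are congruent to $1$ modulo $3$, so they are trivial. Thus $z^*\cJ$ extends to a polarized abelian scheme $\cA\to Y$ of relative dimension $2[M^+:\Q]$. The field $M^+$ acts on it over $F$.

We first pass to a family of $\GL_2$-type, following the method of \cite{ribet}. Let $D$ be the algebra of $M^+$-linear endomorphisms of the rational homology of a fibre which commute with the geometric monodromy of $Y$. On $Y$ the complex conjugate of $W$ is isomorphic to $W^\vee\cong W$. So $D$ is a quaternion algebra over $M^+$ containing $\Q(\zeta)$. By the theorem of the fixed part, $D$ is a Hodge substructure. Under left and right multiplication by $\Q(\zeta)$, the space $D\otimes\C$ decomposes into lines, each of a single Hodge type $(i,-i)$. Each line is spanned by an isomorphism between two eigenspaces with the same Hodge numbers, so $i=0$. Therefore $D$ is the centralizer of $M^+$ in $\End(\cA_{\Qbar})\otimes\Q$, and $G_F$ acts on it by $M^+$-algebra automorphisms.

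For a number field $M\supset\Q(\zeta)$ we have $D\otimes_{M^+}M\cong\mathrm M_2(M)$, so the action is given by a homomorphism $G_F\to\PGL_2(M)$ with finite image. By a theorem of Tate \cite[\S6]{serre}, after enlarging $M$ it lifts to a homomorphism $\delta\colon G_F\to\GL_2(M)$ with finite image. Twist $\cA\otimes_{M^+}M$, in the isogeny category, by the cocycle $\sigma\mapsto\delta(\sigma)^{-1}$. On the twist the action of $\mathrm M_2(M)$ is defined over $F$. An idempotent of rank one cuts out an abelian scheme $\cB\to Y$ of $\GL_2(M)$-type. By construction, $\cA_{\Qbar}$ is an isogeny factor of $\cB_{\Qbar}^2$, and $\cB_{\Qbar}^2$ is isogenous to a power of $\cA_{\Qbar}$.

On $G_{F(\zeta)}$ the representation $\delta$ commutes with $\zeta\in D$, so it is a sum of two characters. Hence over $F(\zeta)$ the representation $V_\lambda(\cB)$ is a twist of $W_\lambda$ by a character. By Lemma~\ref{lem:criterion}, the fibre of $\cB$ at the local point $y=y_v$ is supercuspidal. Theorem~\ref{thm:descent} now shows that $y$, and hence $\alpha$, is algebraic.

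For (1), it suffices by Theorem~\ref{thm:descent} and Corollary~\ref{cor:pushforward} to show that $\cA_y$ has complex multiplication when $\alpha\in\{0,1,\infty\}$. In that case $\cA_y$ is the good reduction of $\cJ$ over a ramified covering of a formal disc around $\alpha$. The local monodromy acts on it by an automorphism \cite{serre-tate}. This automorphism commutes with $\Q(\zeta)$ and has distinct eigenvalues on each $W$. Together they generate a commutative semisimple algebra of degree $2\dim\cA_y$, as required.

For (2), let $A$ and $\varphi$ be as in Theorem~\ref{thm:descent}. Since $y$ is algebraic, $\varphi$ is defined over $\Qbar$. An element $\sigma\in G_F$ acts on torsion points and gives a map $\sigma\colon T(\cB_y)\to T(\cB_{\sigma y})$. Put
\[
\theta_\sigma=s(\sigma)\circ\sigma^{-1}\colon T(\cB_{\sigma y})\to T(\cB_y),
\]
and define $\theta_\sigma$ for $\cA$ by the same formula. The equivariance of $\varphi$ says that for $\cB$ the map $\theta_\sigma$ is induced by $\varphi\circ({}^\sigma\varphi)^{-1}$. Both $s(\sigma)$ and $\sigma$ transform a homomorphism $f$ of abelian schemes over $Y_{\Qbar}$ into ${}^\sigma\! f$, so the maps $\theta_\sigma$ commute with all such homomorphisms. It follows that for $\cA$, too, $\theta_\sigma$ is induced by a quasi-isogeny $\cA_{\sigma y}\to\cA_y$.

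This quasi-isogeny is bijective on Tate modules and respects the Weil pairings. It is therefore an isomorphism $\cJ_{\sigma\alpha}\cong\cJ_\alpha$ of polarized abelian varieties, and $\alpha$ has at most $d$ conjugates over $F$. Finally, $\theta_\sigma=1$ on the open subgroup fixing $y$ and $\varphi$, which gives the last assertion.
\end{proof}

To verify the local hypothesis of the theorem we use the usual description of the reduction of a tame cyclic covering (see \cite{bouw-wewers}).

\begin{lemma}\label{lem:discs}
Let $k/\Q_p$ be finite, with $p\nmid n$ and $\mu_n\subset k$, and let $C$ be the smooth projective curve $y^n=f(r)$ over $k$. For $j=1,2$, suppose that a substitution $r=c_j+\varpi_jR$ over $k$ gives $f=\gamma_jf_j(R)$, where $\gamma_j\in k^\times$ and $f_j$ is a unit for the Gauss valuation. Assume that the two discs $|R|\le1$ are distinct, and that the reductions $C_j\colon y^n=\bar f_j(R)$ are geometrically irreducible of positive genus.

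Then, away from $p$, the rational Tate module of $\Jac C_1\times\Jac C_2$ is a subquotient of that of $\Jac C$, compatibly with the automorphisms of $C$ preserving the two valuations. An element $\sigma$ of the inertia group acts on the $j$-th factor as $\gamma_j^{1/n}/\sigma(\gamma_j^{1/n})\in\mu_n$, up to an inversion independent of $j$.
\end{lemma}

\begin{proof}
Over $k(\gamma_j^{1/n})$ the Gauss valuation has a unique extension to the function field of $C$. Its residue field is the function field of $C_j$, generated by $R$ and $y/\gamma_j^{1/n}$. Having positive genus, $C_1$ and $C_2$ are two components of the stable reduction of $C$. So their Jacobians are factors of the abelian part of the reduction of $\Jac C$. Inertia acts on this part through its action on the special fibre, which fixes $R$ and multiplies $y/\gamma_j^{1/n}$ by the stated root of unity.
\end{proof}

\section{Three real cusps}\label{s:real}

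In this section we use the data $(2N;N,2,N+2)$ of Remark~\ref{rem:data}(1), with $N$ a power of an odd prime $\ell$. Two units on $P$ will appear:
\[
g(z)=\frac{64(1-z)^2}{z^3},\qquad h(z)=\frac{(1-z)^2}{4z}.
\]
The first controls inertia at $2$, and the second controls the representation modulo $2$.

\begin{lemma}\label{lem:inertia-two}
Let $k$ be a finite extension of $\Q_2(\zeta_N)$ with normalized valuation $v$, and let $z\in P(k)$ satisfy $v(z)\le0$ and $N\nmid v(g(z))$. Then for $\lambda\nmid2$ some element of the inertia group has eigenvalues on $V_\lambda(\cJ_z)$ whose ratio has finite order divisible by $\ell$.
\end{lemma}

\begin{proof}
The curve~\eqref{eq:curve} is also given by the equations $r^2=(t-z)/t$ and $y_1^N=(t-1)(t-z)$, with $y=try_1$. As $N$ is odd, we may adjoin $\omega=\sqrt{1-z}$ to $k$. Eliminating $t=z/(1-r^2)$ gives
\[
y_1^N=f(r)=\frac{zr^2(r^2-\omega^2)}{(r^2-1)^2}.
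\]
The space $V_\lambda(\cJ_z)$ is the part of the Tate module on which $\mu_N$ acts by a given faithful character and the involution $r\mapsto-r$ acts by $-1$.

Put $S=R(R+1)$. Since $v(z)\le0$, both $4/z$ and $4(1-z)/z$ have positive valuation. The substitutions $r=1+2R$ and $r=\omega(1+2R)$ give, respectively,
\[
f=\frac{z^2}{16}\cdot\frac{(1+4S)(1+4S/z)}{S^2},\qquad
f=\frac{4(1-z)^2}{z}\cdot\frac{S(1+4S)}{(1-4(1-z)S/z)^2}.
\]
The discs are distinct, as $|r^2-1|<|z|$ on the first and $|r^2-1|=|z|$ on the second. The reductions are the curves $y_1^N=S^{-2}$ and $y_1^N=S$ over the $R$-line. Each contributes one dimension to every faithful character of $\mu_N$. On each of them the involution acts by $R\mapsto R+1$ with rational quotient, hence by $-1$ on the Jacobian.

By Lemma~\ref{lem:discs}, the two characters of inertia on $V_\lambda(\cJ_z)$ are the Kummer characters of $z^2/16$ and $4(1-z)^2/z$ modulo $N$-th powers. Their quotient is the Kummer character of $g(z)$, which is ramified by assumption.
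\end{proof}

\begin{lemma}\label{lem:mod-two}
Let $\lambda\mid 2$. The semisimplified reduction of $W_\lambda$, as a representation of $\pi_1(P_{\Q(\zeta_N)})$, is the sum of the Kummer characters of $z$ and $(1-z)^2/4$ modulo $N$-th powers, composed with one embedding $\mu_N\to\overline\F_2^\times$.
\end{lemma}

\begin{proof}
Consider a point $z\in P(\F_q)$ with $q\equiv1\pmod{2N}$. Let $\phi$ be the quadratic character of $\F_q^\times$ and $\psi$ the appropriate power residue character of order $N$, both extended by zero. The trace of Frobenius at $z$ is
\[
-\sum_{t\in\F_q}\phi\bigl(t(t-z)\bigr)\psi\bigl((t-1)(t-z)\bigr)\equiv\psi(z)+\sum_{t\in\F_q}\psi\bigl((t-1)(t-z)\bigr)\pmod 2 .
\]
In the last sum the terms $t$ and $1+z-t$ are equal, so only $t=(1+z)/2$ survives modulo $2$. As $\psi(-1)=1$, the trace is congruent to $\psi(z)+\psi((1-z)^2/4)$. The two Kummer characters are distinct. The lemma now follows from the Chebotarev density theorem and the linear independence of irreducible characters.
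\end{proof}

\begin{proposition}\label{prop:real}
Every Selmer section $s$ of $P$ over a totally real number field $K$ is geometric.
\end{proposition}

\begin{proof}
Fix a place $v\mid2$ of $K$, with residue field of order $q$, and put $e=v(2)$. Let $\mathcal P$ be the set of odd primes modulo which $q$ has even order. For $\ell\in\mathcal P$ and $N=\ell^j$, some power of $q$ is congruent to $-1$ modulo $N$. So the totally real field $F=K(\zeta_N+\zeta_N^{-1})$ is unramified over $v$, and its residue fields there have order congruent to $-1$ modulo $\ell$. We will apply Theorem~\ref{thm:algebraic} over $F$, with $U=P$.

Suppose first that $x_v$ is a cusp, say $x_v=1$. Let $n\in\Z_\ell$ be the valuation of the Kummer class of $1-z$ at $v$. The Kummer class of $z$ at $v$ is trivial, so that of $g(z)$ has valuation $6e+2n$. In the coordinate $1/(1-z)$ the cusp is $\infty$ and the corresponding valuation is $6e+n$. These two numbers cannot both vanish. We may therefore assume that $x_v\in\{1,\infty\}$ and that the valuation $\nu$ of the Kummer class of $g$ is not divisible by $N$.

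Choose $\lambda\nmid2N$. Let $\Delta'\subset\Delta_P$ be a characteristic open subgroup acting trivially on a lattice in $W_\lambda$ modulo $\lambda$ and on the $N$-th roots of $g$. Over $k=K_v(\zeta_N)$, the neighbourhood defined by $\Delta'$ has a rational cusp above $x_v$, hence $k$-points arbitrarily close to it. We obtain a point $z'\in P(k)$ with $v(z')\le0$ whose section agrees with $s$ modulo $\Delta'$. Then $v(g(z'))\equiv\nu\pmod N$, so Lemma~\ref{lem:inertia-two} applies to $z'$. The eigenvalues of inertia are roots of unity, so its conclusion can be read modulo $\lambda$, and therefore holds for $W_\lambda(s)$. By Theorem~\ref{thm:algebraic}(1), the section $s$ is geometric.

Suppose now that $x_v\in P(K_v)$. After permuting the cusps we may assume that $v(x_v)\le0$ and $v(1-x_v)\le0$. For any $z$ with $v(z)\le0$ we have $v(g(z))\ge6e>0$. Hence, for every $\ell\in\mathcal P$ and all large $j$, Lemma~\ref{lem:inertia-two} allows us to apply Theorem~\ref{thm:algebraic} to each of the functions $z$ and $1-z$. In particular $\alpha=x_v$ is algebraic; put $L=K(\alpha)$. By part (1) of that theorem we may assume that none of the fibres $\cJ_\alpha$, $\cJ_{1-\alpha}$ which occur has complex multiplication.

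Then $\Q(\zeta_N)$ is its own centralizer in the geometric endomorphism algebra of $\cJ_\alpha$. By Faltings's theorem, $V_\lambda(\cJ_\alpha)$ is absolutely irreducible on every open subgroup. So Theorem~\ref{thm:algebraic}(2) implies that on $G_{L(\zeta_N)}$ the representation $W_\lambda(s)$ is a twist of $V_\lambda(\cJ_\alpha)$ by a character.

Take $\lambda\mid2$ and compare the quotients of the two characters in Lemma~\ref{lem:mod-two}. For one choice of sign, the Kummer class of the unit $h(z)/h(\alpha)^{\pm1}$ vanishes in $H^1(G_{L(\zeta_N)},\mu_N)$. It then vanishes in $H^1(G_L,\mu_N)$, since $N$ is a power of an odd prime. One sign occurs for infinitely many $j$, and for this sign the $\ell$-adic Kummer class is zero. The same reasoning applies to $1-z$.

For a place $w\mid\ell$ of $L$, the infinitely $\ell$-divisible elements of $L_w^\times$ are roots of unity. So $x_w$ is a cusp or belongs to the set
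\[
Z=\bigl\{z\in P(\Qbar):\ h(z)\in\mu_\infty\cdot h(\alpha)^{\pm1},\ \ h(1-z)\in\mu_\infty\cdot h(1-\alpha)^{\pm1}\bigr\},
\]
where all choices of signs are allowed. The functions $h(z)$ and $h(1-z)$ are multiplicatively independent modulo constants. An irreducible curve in $\mathbb G_m^2$ which is not a translate of a subtorus has finitely many torsion points \cite{lang}. Hence $Z$ is finite, and it does not depend on $\ell$.

By Proposition~\ref{prop:finite}, it remains to see that the places of $L$ above $\mathcal P$ have strongly positive density. Let $L'\supset L$ be a finite Galois extension of $\Q$. By Lemma~\ref{lem:kummer}(1), $q$ is not a $2^i$-th power in $L'(\mu_{2^i})$ for large $i$. So a set of primes $\ell$ of positive density splits completely in $L'(\mu_{2^i})$ and has the property that $q$ is not a $2^i$-th power modulo $\ell$. All these primes lie in $\mathcal P$.
\end{proof}

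\section{Two conjugate cusps}\label{s:conjugate}

We now treat the situation in which complex conjugation inverts a unit. We use only the datum $(24;17,11,1)$, for which $n_0=4$ and $n_1=2$. The idea of finding new maps to a fixed orbifold on \'etale coverings of a curve goes back to \cite{bogomolov-tschinkel}.

\begin{lemma}\label{lem:inertia-p}
Let $p\ge5$, let $k$ be a finite extension of $\Q_p(\zeta_{24})$ with normalized valuation $v$, and let $z\in k$ be such that $v(z)$ is negative and prime to $3$. Then for $\lambda\nmid p$ some element of the inertia group has eigenvalues on $V_\lambda(\cJ_z)$ whose ratio has finite order divisible by $3$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:discs} to $f=t^{17}(t-1)^{11}(t-z)$ and the substitutions $t=R$ and $t=zR$. The reductions are $y^{24}=R^{17}(R-1)^{11}$ and $y^{24}=R^{28}(R-1)$, with $\gamma_1=-z$ and $\gamma_2=z^{29}$. Each contributes one dimension to $V_\lambda(\cJ_z)$, and $v(\gamma_2/\gamma_1)=28v(z)$ is prime to $3$.
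\end{proof}

For the rest of this section, $s$ is a Selmer section of a hyperbolic curve $U$ over $\Q$, and $\tau\in\cO^\times$ is a nonconstant unit. We assume that:
\begin{quote}
All zeros of $\tau-1$ have even order, and $c(\tau)=\tau^{-1}$ for every complex conjugation $c\in G_\Q$.
\end{quote}
By Lemma~\ref{lem:sign}, every complex conjugation inverts every root $u$ of $\tau$. So $u+u^{-1}$ has a totally real field of definition.

We say that a unit is \textit{torsion at $\ell$} if its $\ell$-adic Kummer class is torsion over its field of definition, or equivalently over any larger number field.

\begin{proposition}\label{prop:tower}
Let $\Sigma$ be a finite set of odd primes. There is $\theta\in\Qbar^\times$ such that $\tau/\theta$ is torsion at every $\ell\in\Sigma$.
\end{proposition}

\begin{proof}
We first choose an auxiliary prime. Let $u_0$ be a square root of $\tau$. Let $L_0$ be a finite Galois extension of $\Q$ containing the field of definition of $u_0$, as well as $\mu_{24}$ and $\mu_\ell$ for $\ell\in\Sigma$. Choose a prime $p$, unramified in $L_0$, whose Frobenius elements are complex conjugations. Then $p\equiv-1$ modulo $24$ and modulo every $\ell\in\Sigma$.

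Fix an embedding $\Qbar\to\Qbar_p$ and a point $\tilde x=\tilde x_p$. The decomposition group $G_p$ acts by $\sigma(u_0)=u_0^{\eta(\sigma)}$, where $\eta$ is its unramified quadratic character. By~\eqref{eq:evaluation}, the value $u_0(\tilde x)$ is conjugate to its inverse. So it is a $p$-adic unit, and it lies in the unramified quadratic extension of $\Q_p$. Replacing $u_0$ by $-u_0$ if necessary, we may assume that $u_0(\tilde x)+1$ is a unit as well.

Put $\varpi=2-\zeta_p-\zeta_p^{-1}$, a uniformizer of the totally ramified extension $k_0=\Q_p(\varpi)$ of $\Q_p$. The group $G_{k_0}$ permutes the $p$ functions $u_1+u_1^{-1}$, where $u_1^p=u_0$. Choose $u_1$ so that the orbit of $u_1+u_1^{-1}$ has odd length, and let $G_{k_1}\subset G_{k_0}$ be its stabilizer.

Now let $\ell\in\Sigma$, let $j\ge0$, and let $u$ be \emph{any} $\ell^j$-th root of $u_1$. Put
\[
z=\frac{u+2+u^{-1}}{\varpi}=\frac{(u+1)^2}{\varpi u},\qquad\text{so that}\qquad z-1=\frac{(u+\zeta_p)(u+\zeta_p^{-1})}{\varpi u}.
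\]
The function $\tau-1$ is the product of the functions $u-\xi$ for $\xi\in\mu_{2p\ell^j}$, and no two of these have a common zero. So each of them has only zeros of even order. Hence the zeros of $z$ have order divisible by $4$, and those of $z-1$ have even order. Let $F_u$ be generated by $\varpi$, by $\zeta_{24}+\zeta_{24}^{-1}$ and by the field of definition of $u+u^{-1}$. It is totally real, and $z$ is a regular function on a neighbourhood of $s|_{G_{F_u}}$.

We check the local hypothesis of Theorem~\ref{thm:algebraic} at the place $v$ of $F_u$ given by our embedding. Let $k$ be the completion, and note that $\zeta_{24}+\zeta_{24}^{-1}\in\Q_p$. The group $G_{k_1}$ permutes the $\ell^j$-th roots of $u_1$ by $u\mapsto\sigma(u)^{\eta(\sigma)}$. This is an affine action on a $\mu_{\ell^j}$-torsor. Its linear part is the product of $\eta$ and the cyclotomic character, which is trivial modulo $\ell$ because $p\equiv-1\pmod\ell$. So $G_{k_1}$ acts through an $\ell$-group, and $[k:k_0]$ is odd. Therefore the residue field of $k$ has order congruent to $-1$ modulo $3$.

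By~\eqref{eq:evaluation}, inertia acts on the roots of $u_0$ as it acts on the roots of the unit $u_0(\tilde x)$. Thus $k\subset\Q_p^{\mathrm{ur}}(\zeta_p,u_1(\tilde x))$, and the ramification index $e(k/k_0)$ divides $2p$. Since $u_0$ is an odd power of $u$, both $u(\tilde x)$ and $u(\tilde x)+1$ are units. It follows that
\[
v\bigl(z(\tilde x)\bigr)=-e(k/k_0),
\]
which is negative and prime to $3$. By Lemma~\ref{lem:inertia-p}, Theorem~\ref{thm:algebraic} applies with the prime $3$. We conclude that $u(\tilde x)$ is algebraic and
\begin{equation}\label{eq:degree}
[F_u(u(\tilde x)):F_u]\le2d,
\end{equation}
where $d$ depends neither on $j$ nor on the choice of $u$.

Put $\theta=\tau(\tilde x)$, and fix $\ell\in\Sigma$. Let $L$ be a number field containing $L_0$, $\mu_p$, $u_1(\tilde x)$ and the field of definition of $u_1$. Choose a compatible system of $\ell$-power roots of $u_1$, with Kummer cocycle $\kappa$ on $G_L$. Their values at $\tilde x$ form a compatible system of roots of $u_1(\tilde x)$, with Kummer cocycle $\kappa'$. We identify the set of all compatible systems of roots of $u_1$ with $\Z_\ell(1)$, and likewise for $u_1(\tilde x)$. Then evaluation at $\tilde x$ is the identity, and $\sigma\in G_L$ acts on the two sets by
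\[
\beta\mapsto\chi(\sigma)\beta+\kappa(\sigma)\qquad\text{and}\qquad \beta\mapsto\chi(\sigma)\beta+\kappa'(\sigma).
\]

Suppose that $\kappa(\sigma)\in(\chi(\sigma)-1)\Z_\ell(1)$. Then the first map has a fixed point $\beta$. For each root $u$ in the system $\beta$ we have $\sigma\in G_{F_u}$, so by~\eqref{eq:degree} the element $\sigma^{(2d)!}$ fixes $u(\tilde x)$. Thus $\beta$ is a periodic point of the second map. As $\ell$ is odd and $\chi(\sigma)\equiv1\pmod\ell$, no sum $1+\chi(\sigma)+\dots+\chi(\sigma)^{n-1}$ vanishes, so a periodic point is fixed. Hence $\kappa'(\sigma)=\kappa(\sigma)$.

By Lemma~\ref{lem:kummer}(3), the unit $u_1/u_1(\tilde x)$ is torsion at $\ell$. Its $2p$-th power is $\tau/\theta$.
\end{proof}

\begin{theorem}\label{thm:conjugate}
Under the above assumption on $\tau$, the section $s$ is geometric.
\end{theorem}

\begin{proof}
For each odd prime $\ell$, let $\theta_\ell$ be given by Proposition~\ref{prop:tower} for $\Sigma=\{3,\ell\}$, and put $\theta=\theta_3$. The constant $\theta_\ell/\theta$ is torsion at $3$, so it is a root of unity. Hence $\tau/\theta$ is torsion at every odd prime.

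Let $L$ be a number field containing $\theta$ and the field of definition of $\tau$. Let $n$ be the number of roots of unity in $L$, and put $f=(\tau/\theta)^n$. The $\ell$-adic Kummer class of $f$ over $L$ is zero for every odd $\ell$. For a place $w\nmid2$ of $L$, the value $f(\tilde x_w)$ is therefore $0$, $\infty$, or a root of unity of $2$-power order. We claim that
\[
\Omega=\{w: f(\tilde x_w)\in\{0,1,\infty\}\}
\]
has strongly positive density. Since $f$ is nonconstant, the local points at the places of $\Omega$ lie in a finite subscheme, so the claim and Proposition~\ref{prop:finite} prove the theorem.

If $\tau/\theta$ is torsion at $2$, then the $2$-adic Kummer class of $f$ is also zero, and $\Omega$ contains all $w\nmid2$. Otherwise, let $L'/L$ be any finite extension. By Lemma~\ref{lem:kummer}(2), some $\sigma\in G_{L'}$ with $\chi(\sigma)\ne1$ fixes a compatible system of $2$-power roots of $f$. Let $2^i$ be the exact power of $2$ dividing $\chi(\sigma)-1$. Consider the places $w\nmid 2$ of $L'$ whose Frobenius acts as $\sigma$ on $\mu_{2^{i+1}}$ and on the $2^i$-th roots of $f$. They have positive density. At such a place $\mu_{2^\infty}(L'_w)=\mu_{2^i}$, and $f(\tilde x_w)$ is $0$, $\infty$ or a $2^i$-th power in $L'_w$. In the last case it must equal $1$. This proves the claim.
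\end{proof}

\section{Curves with three even fibres}\label{s:main}

We can now deduce the main theorem from the results of the last two sections.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s$ be a Selmer section of $U$. Let $e_1,e_3$ be the roots of $X^2+aX+b$, and put $e_2=0$. Since $b<0$, these numbers are totally real, and $e_2$ lies strictly between $e_1$ and $e_3$ in every real embedding. Each function $x-e_i$ has only zeros of even order, so it has a square root $r_i\in\cO$. For $i\neq j$ the function $r_i+r_j$ is a unit, because $(r_i+r_j)(r_i-r_j)=e_j-e_i$.

The square of $r_1r_3$ is $x^2+ax+b$. So $G_\Q$ acts on $r_1r_3$ through a character $\varepsilon\colon G_\Q\to\{\pm1\}$. We distinguish two cases.

\smallskip
Case I. Suppose that $\varepsilon$ is odd. Put $\delta=\sqrt{a^2-4b}$, a totally real number, and
\[
t=\frac{2x+a+2r_1r_3}{\delta},\qquad \beta=\frac{a+2\sqrt b}{\delta}.
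\]
We have $t^{-1}=(2x+a-2r_1r_3)/\delta$ and $\beta^{-1}=(a-2\sqrt b)/\delta$. Hence $t$ is a nonconstant unit, $\beta\ne\beta^{-1}$, and every complex conjugation inverts both $t$ and $\beta$. Moreover,
\[
\frac{(t-\beta)(t-\beta^{-1})}{t}=\frac{4x}{\delta},
\]
so all zeros of $t-\beta$ have even order. Theorem~\ref{thm:conjugate}, applied to $\tau=t/\beta$, shows that $s$ is geometric.

\smallskip
Case II. Suppose that $\varepsilon$ is even. Let $c$ be any complex conjugation. It fixes the $e_i$, so $c(r_i)=\varepsilon_ir_i$ with signs $\varepsilon_i$, and $\varepsilon_1=\varepsilon_3$.

Order the $e_i$ inside the real closed field fixed by $c$. If $e_i<e_j$, then $(\varepsilon_i,\varepsilon_j)\ne(-1,1)$. Indeed, otherwise the unit $u=(r_i+r_j)/\sqrt{e_j-e_i}$ would satisfy $u\cdot c(u)=-1$, contrary to Lemma~\ref{lem:sign}. As $e_2$ lies between $e_1$ and $e_3$, we get $\varepsilon_1=\varepsilon_2=\varepsilon_3$. So every complex conjugation fixes the function
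\[
\xi=x+r_1r_2+r_1r_3+r_2r_3 .
\]

For $\{i,j,k\}=\{1,2,3\}$ we have $\xi-e_i=(r_i+r_j)(r_i+r_k)$, which is a unit. These identities also show that $\xi$ is nonconstant: otherwise all $r_i+r_j$, and hence $x$, would be constant. Therefore
\[
z=\frac{\xi-e_1}{e_3-e_1}
\]
has a totally real field of definition $K$, and defines a nonconstant morphism from a neighbourhood of $s|_{G_K}$ to $P$. The induced section of $P$ is geometric by Proposition~\ref{prop:real}. By Corollary~\ref{cor:pushforward}, so is $s$.
\end{proof}

\end{document}
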